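# The Birkhoff conjecture for algebraic Minkowski and symplectic billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** A planar Minkowski billiard is determined by two convex curves, one for the table and one for the norm. We prove that if both curves are algebraic and some open annulus in phase space is foliated by invariant curves, then both are ellipses. The annulus may be arbitrarily thin and may lie anywhere. No symmetry, closeness to an ellipse, or regularity of a first integral is assumed. This proves the strong form of the Birkhoff conjecture for all algebraic tables, for ordinary and for symplectic billiards. For arbitrary $C^2$ curves we prove that a Minkowski billiard is totally integrable only if the two curves are homothetic ellipses, which answers a question of Ostrover.

## 1. Introduction

Write $[u,v]$ for the determinant of two plane vectors. An *oval* is a positively oriented closed convex $C^2$ curve of positive curvature. Following Albers, Chavez Caliz and Tabachnikov [1], an orbit of the *Minkowski billiard* of two ovals $Q,P$ is a sequence $(z_j)_{j\in\mathbb Z}$, with $z_j\in Q$ for even $j$ and $z_j\in P$ for odd $j$, such that
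$$z_{j+1}-z_{j-1}\ \text{ is a positive multiple of the tangent vector at } z_j. \tag{1}$$
This is the billiard of Gutkin and Tabachnikov [12] in $Q$ for the possibly asymmetric norm $\|v\|=\max_{p\in P}[p,v]$, with the origin inside $P$. If $P$ is a circle, it is the ordinary billiard. If $P=Q$, the sequences $(z_j)$ are the orbits of the *symplectic billiard* [1, 2].

Let $\varphi_j$ be the tangent angle at $z_j$. The phase space is the annulus $\mathcal S=\{0<\varphi_1-\varphi_0<\pi\}$, and $T(z_0,z_1)=(z_2,z_3)$ is an exact twist map. An *invariant curve* always means a non-contractible simple closed $T$-invariant curve in $\mathcal S$. It is a *periodic curve* if all its points are periodic.

The Birkhoff conjecture says that integrable billiards are elliptic. Its strong form assumes only that some open annulus is foliated by invariant curves. The problem of finding all integrable Minkowski billiards is posed in [8].

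**Previous results.**

- *Ordinary billiards.* A foliation of all of $\mathcal S$ forces a circle (Bialy [6]). Bialy and Mironov [7] treated centrally symmetric tables foliated from the boundary up to rotation number $1/4$. Local theorems near ellipses are proved in [3, 14, 15], and the case of polynomial integrals was completed by Glutsyuk [11]. A proof for smooth tables whose annulus is adjacent to the boundary was announced in September 2026 [19]. For an arbitrary interior annulus, the best result I know is Huang's [13], which concerns small perturbations of noncircular ellipses.
- *Symplectic billiards.* Rigidity is known for a foliation of all of $\mathcal S$ (Baracco and Bernardi [4]), in the Bialy–Mironov setting [5], and locally near ellipses [22].
- *Minkowski billiards.* Even the case of a foliation of all of $\mathcal S$ was open. Ostrover asked whether a norm must be Euclidean if the billiard in its own unit ball has such a foliation [10, Bialy's Question 2]. This was known under a rotational symmetry assumption [9].

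Call an oval *algebraic* if it is real analytic and some nonzero polynomial vanishes on it. Its complexification may have any degree and any singularities. Algebraic ovals are dense among all ovals.

**Theorem A.** *For algebraic ovals $Q,P$ the following are equivalent.*

*(a) Some open annulus in $\mathcal S$ is continuously foliated by invariant curves.*

*(b) There is a nonempty open interval $J$ such that every rational $h\in J$ is the rotation number of a periodic curve.*

*(c) $Q$ and $P$ are ellipses.*

**Corollary.** *If the ordinary or the symplectic billiard in an algebraic oval has an open annulus foliated by invariant curves, then the oval is an ellipse. For every other algebraic oval, Mather's $\beta$-function of either billiard has a dense set of corners.*

The last sentence uses Mather's theorem [17] that $\beta$ is differentiable at a rational $h$ exactly when a periodic curve of rotation number $h$ exists.

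**Theorem B.** *For arbitrary ovals $Q,P$, the union of the invariant curves is dense in $\mathcal S$ if and only if $Q$ and $P$ are homothetic ellipses.*

Theorem B contains the total integrability theorems of [6] and [4]. It also answers Ostrover's question. Indeed, after a linear change the norm is $|v|$ plus a linear function, and its unit ball is a disc only if that function vanishes.

I do not prove Theorem A for non-algebraic ovals.

**Method.** Condition (b) gives analytic action-angle variables (§3). Time reversal at the boundary shows that every point of an orbit is a *rational* function of any sufficiently long piece of its past together with one of its future (§4). This continues the action-angle variables meromorphically to all complex angles (§5), and then to a family of compact curves (§6). Liouville's theorem on these curves gives a Joachimsthal-type integral that only ellipses have (§7).

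The algebraic viewpoint on billiards is that of Glutsyuk and Weinreich [11, 23]. Continuation and removal of monodromy appear, for the problem linearized at an ellipse, in [13]. None of the rigidity theorems listed above is used.

## 2. Preliminaries and proof of Theorem B

Differentiating $[z_{j+1}-z_{j-1},dz_j]=0$ shows that the area form
$$\Omega=[\dot z_j,\dot z_{j+1}]\,d\sigma_j\wedge d\sigma_{j+1} \tag{2}$$
does not depend on $j$. Here $\sigma_j$ is any parameter of $z_j$, and the dot is the derivative in that parameter.

In this section we use arclength. Put $b_j=\sin(\varphi_{j+1}-\varphi_j)>0$ and $l_j=|z_{j+1}-z_{j-1}|$, and let $\kappa_j$ be the curvature at $z_j$. The linearization of (1) is
$$b_{j-1}\xi_{j-1}+b_j\xi_{j+1}=\kappa_jl_j\xi_j. \tag{3}$$
By Birkhoff's theorem, invariant curves of twist maps are Lipschitz graphs [18]. Apply this to $T$ and to $(z_1,z_2)\mapsto(z_3,z_4)$. On an invariant curve, each $z_j$ is then an increasing bi-Lipschitz function of $z_0$. Taking limits of difference quotients, we see that *along every orbit on an invariant curve, (3) has a positive solution.*

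**Proof of Theorem B.** Let $\xi$ be a positive solution of (3). Sum the inequalities
$$2v_jv_{j+1}\le \frac{\xi_{j+1}}{\xi_j}v_j^2+\frac{\xi_j}{\xi_{j+1}}v_{j+1}^2$$
with weights $b_j$. For all real $v_j$ we get
$$2\sum_{j=0}^{N-1}b_jv_jv_{j+1}\le\sum_{j=0}^N\kappa_jl_jv_j^2. \tag{4}$$
If invariant curves are dense, (4) holds on all of $\mathcal S$.

Let $A_Q,A_P$ be the enclosed areas and $L_Q,L_P$ the perimeters. Slicing by parallel chords gives
$$\int_{\mathcal S}\kappa_1l_1\,\Omega=2\pi A_Q,\qquad \int_{\mathcal S}\kappa_0l_0\,\Omega=2\pi A_P.$$
The pairs $(z_0,z_1)$ and $(z_2,z_1)$ fill complementary halves of $Q\times P$, so
$$\int_{\mathcal S}(b_0+b_1)\,\Omega=I:=\iint_{Q\times P}\sin^2(\varphi_P-\varphi_Q)\,d\sigma_Q\,d\sigma_P .$$
In (4) take $v_j=\sqrt{A_Q}$ for even $j$ and $v_j=\sqrt{A_P}$ for odd $j$. Integrate, divide by $N$, and let $N\to\infty$. This gives $I\le2\pi\sqrt{A_QA_P}$.

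Now use affine invariance, as in [4]. Apply to both curves an element of $SL_2(\mathbb R)$ that minimizes $L_Q$. The first variation gives $\int_Qe^{2i\varphi}d\sigma=0$, so $I=L_QL_P/2$. Thus $L_QL_P\le4\pi\sqrt{A_QA_P}$, and the isoperimetric inequality forces both curves to be circles. Conversely, two circles have the integral $\varphi_1-\varphi_0$. ∎

Two implications of Theorem A are standard. For (c)⇒(a), make $P$ a circle by a linear map and use the confocal caustics of $Q$. For (a)⇒(b), recall that disjoint invariant curves have different rotation numbers [18]. So the rotation number is continuous and strictly monotone across the leaves. A rational leaf with a non-periodic point would make it locally constant on one side.

It remains to prove (b)⇒(c). **From now on $Q,P$ are algebraic and (b) holds.** Let $\widehat Q,\widehat P$ be the normalizations of their complex projective closures. Write $\Gamma_h$ for the periodic curve of rational rotation number $h\in J$. Fix $h_0\in J$ with prime denominator $n$, larger than a bound depending on $Q,P$ that appears in §6. Put
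$$F=T^n,\qquad \epsilon=n(h-h_0).$$
We use $h$ and $\epsilon$ interchangeably as coordinates.

## 3. Analytic action-angle variables

**Proposition 1.** *Near $\Gamma_{h_0}$ there are real-analytic coordinates $(\theta,h)\in\mathbb R/\mathbb Z\times\mathbb R$ in which*
$$z_{j+2}(\theta,h)=z_j(\theta+h,h),\qquad \Omega=c(h)\,d\theta\wedge dh,\quad c(h_0)\ne0. \tag{5}$$

**Proof.** We use a Newton scheme in which integrability removes the small divisors, in the spirit of Rüssmann [21].

*Preparation.* By the twist condition, $T^k$ advances points above $\Gamma_{p/k}$ by more than $p$ turns, and points below it by less. Hence $\Gamma_{p/k}$ contains all periodic points of rotation number $p/k$.

Along an orbit on this curve, let $\xi$ be a positive solution of (3), and let $\xi'$ be a solution with $\xi'_0=0<\xi'_1$. The Wronskian identity shows that $\xi'_j/\xi_j$ increases. So the advance has positive vertical derivative, and $\Gamma_{p/k}$ is an analytic graph.

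We can therefore choose analytic coordinates $(x,y)$ with $\Gamma_{h_0}=\{y=0\}$, with $\Omega$ a constant multiple of $dx\wedge dy$, and with
$$F=(x+a(x)y+O(y^2),\ y+O(y^2)),\qquad a>0.$$
Replacing $dx$ by a multiple of $a^{-1/2}dx$ and rescaling $y$ accordingly, we get $a=1$.

Write $F_\omega(x,y)=(x+\omega(y),y)$. Let $\Phi_R:(x,y)\mapsto(X,Y)$ be the map defined by $X=x+R_Y(x,Y)$, $y=Y+R_x(x,Y)$. Then $F=F_\omega\circ\Phi_R$ with $\omega=y$ and $R=O(y^3)$. If $R=O(y^k)$, conjugation by $\Phi_{f(x)y^{k-1}}$ changes $R$ by $-f'(x)y^k+O(y^{k+1})$, and the mean of $R$ can be absorbed in $\omega$. So we may assume $R=O(y^M)$, with $M$ as large as we like.

*The Newton step.* Let
$$D_r=\{|y|<r,\ |\operatorname{Im}x|+2|\operatorname{Im}y|<3r\},\qquad W_r(y)=e^{-2\pi(3r-2|\operatorname{Im}y|)},$$
with $r$ small. Suppose that $|\omega'-1|\le\frac12$ and $|R|\le\eta$ on $D_r$. The Fourier coefficients of $R$ satisfy $|R_k|\le\eta W_r^{|k|}$.

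Fix $0<\delta<r/10$ and put $L=\delta^{-1}\log(1/\eta)$. The sign $\lesssim$ allows a factor $L^C$ with an absolute constant $C$. We assume that $\eta$ is less than a sufficiently high power of $1/L$.

Let $1\le k\le L$, and let $y_*\in[-r+\delta,r-\delta]$ satisfy $k\omega(y_*)=p\in\mathbb Z$. For $|\operatorname{Im}x|\le3(r-\delta)$, require the first coordinate of $F^k(x,y)$ to be $x+p$. By Rouché's theorem this equation has a unique solution $y(x)$ with $|y-y_*|<\delta/(10L)$. The solution is holomorphic, real for real $x$, and satisfies $|y(x)-y_*|\lesssim\eta$.

By exactness, the real circle $y=y(x)$ meets its image under $F^k$. It therefore contains a periodic point, which lies on $\Gamma_{h_0+p/(kn)}$. By uniqueness of $y(x)$, the intersection of the two circles is open and closed in the latter, so they coincide. Thus $F^k$ preserves the second coordinate of $(x,y(x))$ for real $x$, and hence for complex $x$. This gives
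$$\Big|\sum_{j=0}^{k-1}R_x(x+jp/k,\,y_*)\Big|\lesssim\eta^2,\qquad\text{so}\qquad |R_{\pm k}(y_*)|\lesssim\eta^2e^{-6\pi k(r-\delta)}. \tag{6}$$

For $0<|k|\le L$ put $d_k=e^{2\pi ik\omega}-1$. Its zeros are real and simple. Summing over the zeros with $|y_*|\le r-\delta$, define
$$\chi_k=\frac{R_k}{d_k}-\sum_{y_*}\frac{R_k(y_*)}{d_k'(y_*)(y-y_*)} .$$
This function is holomorphic for $|y|<r-\delta$.

We have $|d_k|\le2e^{4\pi|k||\operatorname{Im}y|}$. Outside the disjoint discs of radius $1/(10L)$ about the zeros, we also have $1/|d_k|\lesssim1$. Use (6), and the maximum principle inside these discs. For $|y|<r-2\delta$ we obtain
$$|\chi_k|+|d_k\chi_k|\lesssim\eta W_{r-\delta}^{|k|},\qquad |R_k-d_k\chi_k|\lesssim\eta^2W_{r-\delta}^{|k|}.$$
Set $\chi=\sum_{0<|k|\le L}\chi_ke^{2\pi ikx}$. On $D_{r-2\delta}$ the modes of $R$ with $|k|>L$ contribute $\lesssim\eta^2$, so
$$|\chi|+|\chi\circ F_\omega|\lesssim\eta,\qquad |R-R_0+\chi-\chi\circ F_\omega|\lesssim\eta^2.$$
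Up to quadratic errors, generating functions add under composition, and $F_\omega^{-1}\Phi_\chi F_\omega$ equals $\Phi_{\chi\circ F_\omega}$. Cauchy's estimates therefore give
$$\Phi_\chi^{-1}F\Phi_\chi=F_{\omega+R_0'}\circ\Phi_{R^+},\qquad |R^+|\lesssim\eta^2\ \text{ on }D_{r-4\delta}.$$

*Conclusion.* Start with $\eta_0=O(r^M)$, where $M$ is large and $r$ is small. Iterate with $\delta_i=2^{-i}r/20$ and $\eta_{i+1}=\eta_i^{3/2}$. The conjugacies converge on $D_{r/2}$. They give analytic coordinates with $F(\theta,\epsilon)=(\theta+\epsilon,\epsilon)$ and with $\Omega$ as in (5).

The circles with rational $\epsilon$ are the curves $\Gamma_h$, so by continuity $T$ preserves every circle $\epsilon=\text{const}$. For irrational $\epsilon$, the map $T$ commutes there with an irrational rotation, so it is the rotation by $h$. Continuity gives (5). ∎

## 4. An orbit is determined by its two ends

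The coordinates of the $z_j$ are real-analytic functions on $\mathcal S$. For $I\subset\mathbb Z$, let $\mathbb F_I$ be the field generated over $\mathbb C$ by the coordinates of $z_j$, $j\in I$. The field $\mathbb F=\mathbb F_{\mathbb Z}$ has transcendence degree 2 and is algebraic over each $\mathbb F_{\{j,j+1\}}$.

In this section, "automorphism" means an automorphism of $\overline{\mathbb F}$ over $\mathbb C$. The shift $z_j\mapsto z_{j+2}$ extends to one.

Let $\ell_i$ be the line through $z_{i-1}$ parallel to the tangent at $z_i$. It meets the complex curve containing $z_{i-1}$ in $z_{i-1}$, in $z_{i+1}$, and in $d-2$ *residual points*, where $d$ is the degree of that curve.

**Lemma 2.** *For each $i$ there is an automorphism $\iota_i$ that sends $z_{i+j}$ to $z_{i-j}$ for all $j$ and fixes every residual point of $\ell_i$.*

**Proof.** Parametrize the oval containing $z_{j\pm1}$ by its tangent angle, as $z(\varphi)$. Let $e_j$ be the unit tangent at $z_j$. The function $[e_j,z(\varphi)-z(\varphi_j)]$ has a nondegenerate minimum at $\varphi=\varphi_j$. It therefore equals $u^2$ for a local coordinate $u$ that is analytic in $(\varphi,\varphi_j)$.

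Near the boundary circle $\varphi_0=\varphi_1$, law (1) says that $z_{j-1}$ and $z_{j+1}$ have opposite values of $u$. This rule is analytic across the boundary and symmetric in $z_{j\pm1}$. Hence all points of the orbit are analytic germs in $(\varphi_i,u)$ at any point $(\varphi_*,0)$, and $u\mapsto-u$ reverses the orbit about $i$.

Choose $\varphi_*$ generic. Then the limiting line $\ell_i$ is a simple tangent and is transversal to the complex curve at $d-2$ other finite points. So the residual points are analytic in $(\varphi_i,u^2)$. Thus $u\mapsto-u$ acts as required on the field generated by $\mathbb F$ and these points. Extend it to $\overline{\mathbb F}$. ∎

**Lemma 3.** *An automorphism that fixes all but finitely many $z_j$ fixes all of them.*

**Proof.** Let $H$ be the group of such automorphisms. Call $\{j:gz_j\neq z_j\}$ the support of $g$.

*The orbits $O_j=Hz_j$ are finite.* This step adapts an argument of Willis [24]. Elements supported in $[a,\infty)$ send $z_a$ to only finitely many points. Each of these is reached by an element supported in $[a,a+N)$, for some $N$. By the shift symmetry, $N$ can be taken independent of $a$.

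Correcting one index at a time from the left, write any $g\in H$ as $g_ag_{a+1}\cdots g_{-N}\,g'$. Here $g_i$ is supported in $[i,i+N)$, and $g'$ fixes $z_j$ for $j\le-N$. All the $g_i$ fix $z_0$, so $g^{-1}z_0=g'^{-1}z_0$. This is one of the finitely many conjugates of $z_0$ over $\mathbb F_{(-\infty,-N]}$. Hence $O_0$ is finite, and likewise every $O_j$.

*If $g\in H$ acts trivially on $O_{i-1}\cup O_i$, it acts trivially on $O_{i+1}$.* These $g$ form a normal subgroup of $H$, so it suffices to show that they fix $z_{i+1}$. The point $w=gz_{i+1}$ lies on $\ell_i$ and differs from $z_{i-1}$. If $w\ne z_{i+1}$, then $w$ is residual. Since $\iota_i$ normalizes $H$,
$$w=\iota_iw\in\iota_iO_{i+1}=O_{i-1}.$$
But then $gw=w=gz_{i+1}$, a contradiction.

The same holds in the backward direction. So the finite-index subgroup acting trivially on $O_0\cup O_1$ fixes every $z_j$, and the $H$-orbit of the whole sequence $(z_j)$ is finite. If some $g\in H$ had nonempty support, its conjugates under the shift would give infinitely many different sequences. ∎

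**Proposition 4.** *There is $k$ such that, for all $a<b$,*
$$\mathbb F_{[a-k,\,b+k]}=\mathbb F_{[a-k,\,a]\cup[b,\,b+k]}.$$

**Proof.** The degree of $z_{i+1}$ over $\mathbb F_{[i-k,i]}$ is non-increasing in $k$ and depends on $i$ only through its parity. Choose $k\geq1$ for which it equals the degree over $\mathbb F_{(-\infty,i]}$. Then
$$\mathbb F_{(-\infty,i+1]}=\mathbb F_{(-\infty,i]}\otimes_{\mathbb F_{[i-k,i]}}\mathbb F_{[i-k,i+1]}. \tag{7}$$
Let an automorphism $g$ fix $z_j$ for $j\in[a-k,a]\cup[b,b+k]$. Put $w_j=gz_j$ for $a<j<b$, and $w_j=z_j$ otherwise.

On every block of $k+2$ consecutive indices, the assignment $z_j\mapsto w_j$ agrees with $g$ or with the identity. By (7) and induction on $i$, it defines an embedding of $\mathbb F$ over $\mathbb F_{(-\infty,a]}$. This embedding extends to an automorphism, so $w_j=z_j$ by Lemma 3. The proposition follows by Galois theory. ∎

## 5. Continuation to all complex angles

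**Lemma 5.** *Let $U\subset\mathbb C$ be a disc containing $\{|u|\le3R\}$. Let*
$$F(u,e)=(u+e+O(e^2),\ e+O(e^2))$$
*be holomorphic near $U\times\{0\}$. Let $\Psi$ be a holomorphic germ at $(0,0)$ with*
$$\Psi(\theta,0)=(\theta,0),\qquad F(\Psi(\theta,\epsilon))=\Psi(\theta+\epsilon,\epsilon).$$
*Then $\Psi$ extends holomorphically to a neighbourhood of $\{|\theta|\le R\}\times\{0\}$.*

**Proof.** Comparing Taylor coefficients shows that the second component of $\Psi$ is $\epsilon+O(\epsilon^2)$. It also shows that the second component of $F$ is $e+O(e^3)$ near $0$, and hence along all of $U$. Therefore
$$F^j(u,e)=(u+je+O(e),\ e+O(e^2))$$
uniformly in $j\in\mathbb Z$, as long as $u$ and $u+je$ lie in a fixed compact subset of $U$.

Suppose $\Psi$ is holomorphic near $\{|\theta|\le r\}\times\{0\}$, with $r\le R$. Fix a small $\epsilon_0>0$. For $|\epsilon|=\epsilon_0$, the formula $\Psi(\theta+j\epsilon,\epsilon)=F^j\Psi(\theta,\epsilon)$ extends $\Psi(\cdot,\epsilon)$ holomorphically, with a uniform bound, to
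$$\big(\{|\theta|<r\}+\mathbb R\epsilon\big)\cap\{|\theta|<2r\}.$$
Take $\theta_1$ with $|\theta_1|=r/2$. For every such $\epsilon$, this region contains the disc of radius $r/2$ about $\theta_1$. For one third of the circle $|\epsilon|=\epsilon_0$, it contains the disc of radius $3r/4$.

Let $c_m(\epsilon)$ be the Taylor coefficients of $\Psi(\cdot,\epsilon)$ at $\theta_1$. They are holomorphic for $|\epsilon|\le\epsilon_0$. Seen from $|\epsilon|\le\epsilon_0/2$, that third of the circle has harmonic measure at least $1/9$. Since $\log|c_m|$ is subharmonic,
$$|c_m(\epsilon)|\le C(\nu r/2)^{-m}\quad\text{for }|\epsilon|\le\epsilon_0/2,\qquad \nu=(3/2)^{1/9}>1.$$
Varying $\theta_1$, we extend $\Psi$ to a neighbourhood of $\{|\theta|<(1+\nu)r/2\}\times\{0\}$. Repeat finitely many times. ∎

**The complexified periodic curve.** The nonzero algebraic function $z_{2n}-z_0$ vanishes on $\Gamma_{h_0}$. So the coordinates of $z_j(\theta,h_0)$, $0\le j<2n$, generate the function field of a compact Riemann surface $C$. They define a map $\theta\mapsto\gamma(\theta)\in C$.

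Outside a finite set $Z\subset C$, the $z_j$ are finite smooth points of their curves, consecutive tangents are not parallel, and $(z_0,z_1)$ immerses $C$ in $\widehat Q\times\widehat P$. At each such point, the implicit function theorem continues $F$ to a holomorphic germ. This germ preserves $\Omega$ and fixes the local branch of $C$ pointwise.

Its differential is thus a shear $v\mapsto v+\text{const}\cdot\Omega(V,v)V$, where $V$ is tangent to $C$ and defined up to sign. The differential is rational in the $z_j$, so $V\otimes V$ is meromorphic on $C$. By (5), a suitable choice of the constant gives
$$\gamma'(\theta)=\pm V(\gamma(\theta)). \tag{8}$$
Add the zeros of $V$ to $Z$.

**Proposition 6.** *The functions $z_j(\theta,h)$ extend meromorphically to a neighbourhood of $\mathbb C\times\{h_0\}$.*

**Proof.** For complex $h$ near $h_0$, let $\rho(h)>0$ be the supremum of those $y$ for which $z_0,z_1$ extend meromorphically near $\{0\le\operatorname{Im}\theta\le y\}\times\{h\}$.

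This function is lower semicontinuous, and it is superharmonic or identically infinite. That is Levi's theorem on the radius of meromorphy [16]. In the present periodic form it follows by applying Levi's continuity principle to the discs $\theta=x+tg(h)$, with $x\in\mathbb R$ and $0\le t\le1$, where $g$ is a polynomial satisfying $0<\operatorname{Im}g<\rho$ on the boundary circle.

Suppose $\rho_0=\rho(h_0)<\infty$.

*Step 1: one boundary point is regular.* By (8), $\gamma$ is 1-Lipschitz for the singular flat metric on $C$ with $|V|=1$. So $\gamma$ extends continuously to the line $\operatorname{Im}\theta=\rho_0$. By boundary uniqueness it is not constant there. Hence $\gamma(\theta_*)\notin Z$ for some $\theta_*$ on this line, and by (8) $\gamma$ is biholomorphic near $\theta_*$.

Near the corresponding point of $\widehat Q\times\widehat P$, choose coordinates $(u,e)$ in which $C$ is $\{e=0\}$, $u=\theta$ on $C$, and $F$ has the form in Lemma 5. Apply that lemma to $\Psi=(z_0,z_1)$, centred at a generic point just below $\theta_*$. With $k$ from Proposition 4, we find that $z_0,\dots,z_k$ are holomorphic on $B\times\Delta$. Here $B$ is a disc of some radius $3\delta<\rho_0$ about $\theta_*$, and $\Delta$ is a disc about $h_0$.

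*Step 2: regularity spreads.* Let $h\ne h_0$ be real and close to $h_0$, so that $\rho(h)>\rho_0-\delta$ and $|\epsilon|<\delta$. Let $I$ be any vertical segment from height $\rho_0-\delta$ to height $\rho_0+\delta$. Since $nh\equiv\epsilon\pmod1$, there are integers $a\ll0\ll b$ such that $I+ah$ and $I+bh$ lie in $B+\mathbb Z$.

By (5), the functions $z_{2a},\dots,z_{2a+k}$ and $z_{2b},\dots,z_{2b+k}$ are holomorphic near $I\times\{h\}$. By Proposition 4, $z_0$ and $z_1$ are rational functions of them. The denominators do not vanish identically in $(\theta,h)$, because $(\theta,h)$ are coordinates on an open subset of $\mathcal S$. So $z_0,z_1$ extend meromorphically along every such segment, and $\rho(h)\ge\rho_0+\delta$.

A line segment is not thin at its endpoint [20, §3.8]. Hence $\rho(h_0)=\liminf\rho(h)$ as real $h\downarrow h_0$. This gives $\rho_0\ge\rho_0+\delta$, a contradiction. The lower half-plane follows by complex conjugation. ∎

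## 6. Compact invariant curves

**A local form of the reflection law.** At a point of $\widehat Q$ or $\widehat P$, choose linear coordinates $(X,Y)$ in which the limiting tangent is horizontal. Choose a local parameter $t$ in which the slope $dY/dX$ is $t^N$. Apart from a constant term, $X$ starts with a multiple of $t^a$. Here $a>0$ at finite points and $a<0$ at points at infinity. Also $a+N\ne0$, since $dY$ has no residue. Only finitely many pairs $(a,N)$ occur.

The chord from $t$ to $wt$ has slope $t^NM(t,w)$, where
$$M(0,w)=\frac{a\,(w^{a+N}-1)}{(a+N)(w^a-1)},\qquad M(t,w)=1+\tfrac N2(w-1)+O((w-1)^2). \tag{9}$$
The function $M$ is holomorphic near $(0,w)$ if $w=1$ or $w^a\neq1$.

Suppose a point of $\widehat Q$ and a point of $\widehat P$ have the same limiting tangent direction. Replace the two local parameters by roots of them, so that both slopes are $t^N$, with $N$ the least common multiple of the two exponents. Formula (9) remains valid with the new exponents.

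For an orbit near these points, let $t_j$ be the parameter of $z_j$ and put $w_j=t_{j+2}/t_j$. Write $M_j$ for the function $M$ of the curve containing $z_j$. The reflection law becomes
$$t_{j+1}^N=t_j^NM_j(t_j,w_j),\qquad w_j^N=M_j(t_j,w_j)\,M_{j+1}(t_{j+1},w_{j+1}). \tag{10}$$

**Proposition 7.** *For a small disc $\Delta$ about $h_0$, all $z_j$ are meromorphic on a surface $\mathcal E$ of one of two kinds:*

- *a family of elliptic curves $\mathbb C/(\mathbb Z+\tau(h)\mathbb Z)$ over $\Delta$, with fibre coordinate $\theta$;*
- *the product $\mathbb P^1\times\Delta$, with fibre coordinate $\zeta=e^{2\pi i\theta}$.*

*Consequently $\mathbb F$ is finitely generated over $\mathbb C$.*

**Proof.** The map $\gamma$ is now defined on $\mathbb C$. By (8), two points with the same image outside $Z$ and the same derivative differ by a period of $\gamma$. So either $\gamma$ has a non-real period, or it has bounded valence on $\mathbb C/\mathbb Z$. In the second case, Picard's theorem shows that all $z_j(\cdot,h_0)$ are rational in $\zeta$.

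*Case 1: $\gamma$ has a non-real period $\tau_0$.* Near a generic point $(\theta_1,h_0)$ and near $(\theta_1+\tau_0,h_0)$, the map $(z_0,z_1)$ conjugates the shear $(\theta,\epsilon)\mapsto(\theta+\epsilon,\epsilon)$ to the same germ of $F$. The transition map therefore commutes with the shear.

A holomorphic germ invariant under the shear does not depend on $\theta$, as one sees by expanding in $\epsilon$. Apply this to the second component of the transition map and to the $\theta$-derivative of the first. The transition map has the form
$$(\theta,\epsilon)\mapsto(A(\epsilon)\theta+\tau(\epsilon),\ \epsilon A(\epsilon)),\qquad A(0)=1,\quad\tau(0)=\tau_0 .$$
If $A=1+a\epsilon^m+\cdots$, it multiplies $\Omega$ by $1+(m+2)a\epsilon^m+\cdots$. It preserves $\Omega$, so $A\equiv1$. Thus $\tau$ is a period of the $z_j$, and Proposition 6 gives the first alternative.

*Case 2: the $z_j(\cdot,h_0)$ are rational in $\zeta$.* We treat $\zeta=0$; the end $\zeta=\infty$ is the same.

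On $h=h_0$ we have $z_{j+2}(\zeta)=z_j(\lambda\zeta)$ with $\lambda=e^{2\pi ih_0}$. As $\zeta\to0$, the points $z_0$ and $z_2$ tend to the same point of $\widehat Q$, and the ratio of their local parameters tends to an $n$-th root of unity. Since $n$ is a large prime, $M(0,\cdot)$ is finite and nonzero there. So the slopes at $z_0$ and $z_1$ vanish to the same order in $\zeta$.

Hence (10) applies, with holomorphic germs $t_j(\zeta)$ of a common order $r\geq1$ that satisfy $t_{j+2}(\zeta)=t_j(\lambda\zeta)$. All the $w_j$ tend to $w_*=\lambda^r$.

If $w_*=1$, then (9) and (10) give $(w_{j+1}-1)/(w_j-1)\to1$. Since $w_0\not\equiv1$, this contradicts $w_0w_2\cdots w_{2n-2}=1$. So $w_*$ is a primitive $n$-th root of unity, and it solves
$$w^N=M_0(0,w)M_1(0,w).$$
Only finitely many such equations occur. We take $n$ so large that any of them satisfied by a primitive $n$-th root of unity is an identity. We also require that the functions $M_j(0,\cdot)$ have no zero, pole or critical point at such a root.

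Then (10) defines holomorphic germs $(t_j,w_j)\mapsto(t_{j+1},w_{j+1})$ at $(0,w_*)$, with $w_{j+1}=w_j+O(t_j)$. Use the local coordinates $t=t_0$ and $e=t_{2n}/t_0-1=w_0^n-1+O(t)$. In them
$$F(t,e)=(t(1+e),\ e+g(t,e)),\qquad g(0,e)=0.$$
The periodic curve is $e=0$, so $g(t,0)=0$. Since $\det DF=1$ along it, $g_e(t,0)=0$. Hence $g=O(te^2)$.

Fix a small generic $\varrho>0$. Near $\{|\zeta|=\varrho\}\times\{h_0\}$, the coordinates $(t,e)$ are holomorphic functions $\Psi(\zeta,\epsilon)$. They satisfy $F\Psi(\zeta,\epsilon)=\Psi(e^{2\pi i\epsilon}\zeta,\epsilon)$. The first component of this equation shows that the coordinate $e$ equals $2\pi i\epsilon\,(r+O(\varrho)+O(\epsilon))$.

Let $\epsilon\in i\mathbb R_+$ be small, so that the initial value $e_0$ has argument close to $\pi$, and iterate $F$. As long as $|e-e_0|<|e_0|/10$, each step multiplies $|t|$ by at most $1-|e_0|/2$. The total change of $e$ is then $O(\varrho|e_0|)$, so this condition holds forever.

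The functional equation thus extends $\Psi(\cdot,\epsilon)$ to a bounded holomorphic map on $0<|\zeta|\le\varrho$. Its Laurent coefficients of negative index are holomorphic in $\epsilon$ and vanish for these $\epsilon$, so they vanish identically. Hence $\Psi$ is holomorphic on $\{|\zeta|\le\varrho\}\times\Delta$, which gives the second alternative.

*Finite generation.* The coordinates of $z_0,z_1$ are rational in $\wp(\theta),\wp'(\theta)$ in Case 1, and in $\zeta$ in Case 2. They involve finitely many coefficients, which are meromorphic in $h$. Adjoin to all these functions $\wp(h),\wp'(h)$ and the Weierstrass invariants in Case 1, and $e^{2\pi ih}$ in Case 2. By (5) and the addition theorem, the resulting finitely generated field contains $\mathbb F$. So $\mathbb F$ is finitely generated. ∎

## 7. The curves are ellipses

Consider the curve in $\widehat Q\times\widehat P$ on which the two tangent directions agree. Let $\Sigma$ be the normalization of its component containing the circle $\varphi_0=\varphi_1$. It maps onto both $\widehat Q$ and $\widehat P$. The common tangent direction is a map $G:\Sigma\to\mathbb P^1$.

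**Lemma 8.** *$G$ is unramified at every point of $\Sigma$ that lies over finite points of both curves.*

**Proof.** Use the notation of (10), with exponents $a,a'\ge1$ for the two curves. The branch of $\Sigma$ is $t_0=t_1$, the ramification index of $G$ is $N$, and the original local parameters are coprime powers of $t_0$ and $t_1$. Put $m=a+a'+N$. We show that $m$ divides 3, which forces $N=1$.

The rule $u\mapsto-u$ from Lemma 2 continues analytically along $\Sigma$, outside a finite set. Near our point it is given by (10), with $(t,w)=(t_0,w_0)$ near $(0,1)$. This embeds $\mathbb F$ in the field of meromorphic germs at $(0,1)$. By (2), (9) and (10),
$$T(t,w)=\big(tw,\ w+O((w-1)^2)\big),\qquad \Omega=(\text{unit})\cdot t^m(w-1)\,\frac{dt}t\wedge dw. \tag{11}$$

Consider the valuation $\operatorname{ord}_t$ on $\mathbb F$. Let $\mu_0,\mu_1$ be the slopes at $z_0,z_1$. By Proposition 7, $\mathbb F$ is finite over $\mathbb C(\mu_0,\mu_1)$. So the residue field is finite over $\mathbb C(\mu_1/\mu_0)$, and it is the function field of a compact Riemann surface $E$.

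The residue of $\mu_1/\mu_0$ is $M_0(0,w)$, which has nonzero derivative at $1$. Hence $w-1$ is a local coordinate at a point $o\in E$. The map $T$ induces an automorphism of $E$ that fixes $o$ with multiplier 1.

By the coprimality noted above, there is $f\in\mathbb F$ equal to $t$ times a unit. Let $\psi$ be the residue along $t=0$ of the 2-form $f^{-m}\Omega$. To see that $\psi$ is a meromorphic 1-form on $E$, choose $v\in\mathbb F$ of order zero with nonconstant residue, and write $f^{-m}\Omega=g\,\frac{df}f\wedge dv$ with $g\in\mathbb F$. Then $\psi=g\,dv$ on $E$. By (11), $\psi$ has a simple zero at $o$.

Let $R$ be the residue of $(f\circ T)/f$. It is nonconstant by (11). Invariance of $\Omega$ gives
$$R^m\,T^*\psi=\psi .$$
So $T$ is not the identity on $E$. As it has a fixed point of multiplier 1, we must have $E=\mathbb P^1$, with $T$ a translation of $E\setminus\{o\}$.

Along each orbit of this translation, the orders of $\psi$ are congruent modulo $m$ and eventually zero. So they are all divisible by $m$. The total order of $\psi$ is $-2$, and its order at $o$ is $1$. Hence $m$ divides 3. ∎

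**Choice of parameters.** By Proposition 7, $\widehat Q$ and $\widehat P$ have genus at most 1. We choose 1-forms $\alpha_Q,\alpha_P$ on them that are real and positive along the ovals.

On a curve of genus 1, take a holomorphic form. On a curve of genus 0, the oval is the whole real locus, so the points at infinity come in conjugate pairs. Pick one pair, choose a coordinate $s$ in which this pair is $\{0,\infty\}$ and the oval is $|s|=1$, and take $\pm ds/(is)$.

If both curves have genus 0, we can arrange one of the following.

- **(i)** The asymptotic directions at the poles of $\alpha_Q$ differ from those at the poles of $\alpha_P$.
- **(ii)** Each curve has exactly two points at infinity.

Indeed, suppose no choice satisfies (i). Then all asymptotic directions of both curves lie in a single set $\{v,\bar v\}\subset\mathbb P^1$. By Lemma 8, $G$ is unramified over the complement of this set. By Riemann–Hurwitz, $v$ and $\bar v$ each have one preimage in $\Sigma$, which gives (ii).

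From now on, dots denote derivatives with respect to these forms. Put $K_j=[\dot z_j,\dot z_{j+1}]\in\mathbb F$.

**Lemma 9.** *Each $K_j$ is a function of $h$ alone.*

**Proof.** By symmetry take $j=0$. Let $\Theta$ be the pullback of $\alpha_Q\wedge\alpha_P$ to $\mathcal E$ by $(z_0,z_1)$. By (2) and (5),
$$K_0\,\Theta=c(h)\,d\theta\wedge dh.$$
We show that $K_0$ vanishes along no curve $D\subset\mathcal E$. Then $1/K_0$ is holomorphic on $\mathcal E$, and so it is constant on the compact fibres.

The form $\Theta$ is a pullback of a logarithmic form, so its poles are at most simple. Along $\zeta=0$ and $\zeta=\infty$ the form $d\theta\wedge dh$ has a simple pole, so $K_0$ does not vanish there. Any other zero curve $D$ of $K_0$ must be a pole of $\Theta$. Then at least one of $z_0,z_1$ maps $D$ to a pole of its form. Say $z_0$ does.

*Suppose $z_1$ does not.* The residue of $\Theta$ is a multiple of $z_1^*\alpha_P|_D$, so $z_1$ is nonconstant on $D$. Then $\dot z_0$ has a pole in a fixed direction, while the direction of $\dot z_1$ varies. So $K_0$ has a pole along $D$.

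*Suppose both do.* In case (i), $\dot z_0$ and $\dot z_1$ have poles in different directions, so again $K_0$ has a pole.

In case (ii), $K_0$ is a nonzero Laurent polynomial in the coordinates $s,s'$ of the two curves. It is real on $|s|=|s'|=1$, so its set of exponents is symmetric about the origin. Near a generic point of $D=\{t=0\}$, write $s=t^ru$ and $s'=t^{r'}u'$ with units $u,u'$. The residue of $\Theta$ is a multiple of $d\log(u'^{\,r}/u^{r'})$, so $u'^{\,r}/u^{r'}$ is nonconstant on $D$. Therefore distinct monomials of the same order in $t$ cannot cancel. The order of $K_0$ along $D$ is thus the minimum of $ir+i'r'$ over its exponents $(i,i')$. By symmetry this minimum is at most 0.

In every case we contradict the vanishing of $K_0$ on $D$. ∎

**End of the proof of Theorem A.** By Lemma 9 and (5), $K_2=K_0$ and $dK_0\wedge dK_1=0$. So $\Pi(K_0,K_1)=0$ for an irreducible polynomial $\Pi$. These are identities in $\mathbb F$, and so they hold on all of $\mathcal S$.

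Parametrize $Q$ as $z(\sigma)$ with $d\sigma=\alpha_Q$. By (1),
$$\frac{K_1}{K_0}=\frac{[z_2-z_0,\dot z_2]}{[\dot z_0,z_2-z_0]}. \tag{12}$$
Fix a small $\delta>0$ and consider the chords from $z_0=z(\sigma)$ to $z_2=z(\sigma+\delta)$. The $\sigma$-derivative of the area they cut off is half the difference of the numerator and denominator in (12). At a maximum of this area, therefore, $K_1=K_0$.

This common value is positive and tends to 0 with $\delta$. So $\Pi$ vanishes at infinitely many points of the diagonal. Since $\Pi$ is irreducible, $K_0=K_1=K_2$ identically.

By (12) and its analogue for $P$, each of the two ovals satisfies
$$[z(b)-z(a),\ \dot z(a)+\dot z(b)]=0\qquad\text{for all }a,b.$$
Applying $\partial_a\partial_b$ gives $[\ddot z(a),\dot z(b)]+[\dot z(a),\ddot z(b)]=0$. Fix two values of $b$ with independent tangents. This yields $\ddot z=A\dot z$ for a constant real matrix $A$. An oval satisfying such an equation is an ellipse. This proves (b)⇒(c). ∎

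## References

1. P. Albers, A. Chavez Caliz, S. Tabachnikov, *Symplectic billiards as Minkowski billiards*, arXiv:2607.05986.
2. P. Albers, S. Tabachnikov, *Introducing symplectic billiards*, Adv. Math. 333 (2018).
3. A. Avila, J. De Simoi, V. Kaloshin, *An integrable deformation of an ellipse of small eccentricity is an ellipse*, Ann. of Math. 184 (2016).
4. L. Baracco, O. Bernardi, *Totally integrable symplectic billiards are ellipses*, Adv. Math. 454 (2024).
5. L. Baracco, O. Bernardi, A. Nardi, *Bialy–Mironov type rigidity for centrally symmetric symplectic billiards*, arXiv:2402.19154.
6. M. Bialy, *Convex billiards and a theorem by E. Hopf*, Math. Z. 214 (1993).
7. M. Bialy, A. Mironov, *The Birkhoff–Poritsky conjecture for centrally-symmetric billiard tables*, Ann. of Math. 196 (2022).
8. M. Bialy, A. Mironov, *Integrable billiards and related topics*, arXiv:2510.03790.
9. M. Bialy, D. Tsodikovich, *Billiard tables with rotational symmetry*, arXiv:2106.06956.
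10. A. Chávez Cáliz, L. Deschamps, L. Maier (eds.), *Open problems in billiards and quantitative symplectic geometry*, arXiv:2602.12896.
11. A. Glutsyuk, *On polynomially integrable Birkhoff billiards on surfaces of constant curvature*, J. Eur. Math. Soc. 23 (2021).
12. E. Gutkin, S. Tabachnikov, *Billiards in Finsler and Minkowski geometries*, J. Geom. Phys. 40 (2002).
13. G. Huang, *Interior caustics and rigidity near noncircular ellipses*, arXiv:2610.24848.
14. V. Kaloshin, A. Sorrentino, *On the local Birkhoff conjecture for convex billiards*, Ann. of Math. 188 (2018).
15. I. Koval, *Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse*, arXiv:2111.12171.
16. E. E. Levi, *Studii sui punti singolari essenziali delle funzioni analitiche di due o più variabili complesse*, Ann. Mat. Pura Appl. 17 (1910).
17. J. Mather, *Differentiability of the minimal average action as a function of the rotation number*, Bol. Soc. Brasil. Mat. 21 (1990).
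18. J. Mather, G. Forni, *Action minimizing orbits in Hamiltonian systems*, Lecture Notes in Math. 1589 (1994).
19. OpenAI, *Continuous phase foliations create analytic caustic collars* and *Rigidity of smooth billiards with a continuous caustic collar*, preprints, September 2026, as cited in [13].
20. T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.
21. H. Rüssmann, *Über die Normalform analytischer Hamiltonscher Differentialgleichungen in der Nähe einer Gleichgewichtslösung*, Math. Ann. 169 (1967).
22. D. Tsodikovich, *Local rigidity for symplectic billiards*, arXiv:2501.08849.
23. M. Weinreich, *The dynamical degree of billiards in an algebraic curve*, arXiv:2305.14287.
24. G. Willis, *The structure of totally disconnected, locally compact groups*, Math. Ann. 300 (1994).
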